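\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\AF}{\operatorname{AF}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sy}{\mathbb{S}}

\title{Infinite Families on Every Adams Line Above the First}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $s\geq2$, we prove that infinitely many classes on the $s$-line of the mod 2 Adams spectral sequence detect nonzero elements of the stable stems. Thus the finiteness predicted by Joel Cohen's Doomsday Conjecture holds on the lines $s=0,1$ and on no others. Starting from a vanishing theorem of Weinan Lin, we show that any bounded part of the spectral sequence near stem $2^j$ is computed by a two-cell complex once $j$ is large. This determines the exact filtrations of products of Mahowald's elements $\eta_j$ with $v_1$-periodic classes. The lines $s\equiv2\pmod4$ call for a hidden extension and a second factor $\eta_i$. We also show that no choice of $\eta_j$ has order two when $j\geq8$.
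\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The mod 2 Adams spectral sequence
\[
E_2^{s,t}=\Ext_{\mathcal A}^{s,t}(\F,\F)\Longrightarrow\pi_{t-s}S
\]
sorts the homotopy groups of the 2-complete sphere $S$ into horizontal lines, one for each filtration $s$. Each line with $s\geq1$ is infinite on the $E_2$ page, and one would like to know how much of it is left at $E_\infty$. A prediction of Joel Cohen appears in the problem list \cite{Milgram} of 1971:

\begin{conj}[Doomsday]
For each $s$, the vector space $\bigoplus_tE_\infty^{s,t}$ is finite-dimensional.
\end{conj}

This is a separate assertion for each line. It is clear for $s=0$, and for $s=1$ it follows from Adams's differentials $d_2(h_j)=h_0h_{j-1}^2\neq0$ for $j\geq4$ (\cite{Adams}). In 1977, Mahowald showed that it is false for $s=2$:

\begin{thm}[\cite{MahowaldEta}]\label{thm:eta}
For $j\geq3$, the class $h_1h_j$ detects an element $\eta_j\in\pi_{2^j}S$.
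\end{thm}

Four years later, Bruner applied a power operation to these elements and reached the next line:

\begin{thm}[\cite{Bruner}]
For $j\geq5$, the class $h_2h_j^2$ detects a nonzero element of $\pi_*S$.
\end{thm}

R.~Cohen (\cite{Cohen}) found an infinite family on the 3-line at odd primes. Minami (\cite{Minami}) later proposed that finiteness should be expected along each $\mathrm{Sq}^0$ family instead of along each line. These developments leave open which lines are finite at $E_\infty$. We answer this at the prime 2.

\begin{thm}[Main Theorem]\label{thm:main}
For every $s\geq2$ there is an element $\beta\in\pi_*S$ such that $\beta\eta_j$ is nonzero of Adams filtration exactly $s$ for all sufficiently large $j$. Consequently, $\bigoplus_tE_\infty^{s,t}$ is finite-dimensional if and only if $s\leq1$.
\end{thm}

\begin{rem}
The element $\beta$ is $v_1$-periodic unless $s\equiv2\pmod4$. For $s=4k+6$ with $k\geq2$ we take $\beta=\rho_{8k+7}\eta_i$, where $\rho_{8k+7}$ generates the image of $J$ and $i$ is large. We do not estimate how large $j$ must be, and we do not treat odd primes.
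\end{rem}

The products $\beta\eta_j$ are natural candidates, and the interaction of $\eta_j$ with the image of $J$ was already studied by Mahowald (\cite{MahowaldEHP}). The difficulty is to pin down their filtrations. The $E_2$ page is completely known only through the 5-line (\cite{WHLin}, \cite{Chen}), while a class on the $s$-line can be hit from any of the lines $0,\dots,s-2$. Our starting point is a recent theorem of Weinan Lin, which holds on all lines at once:

\begin{thm}[{\cite[Theorem 1.3]{WLin}}]\label{thm:lin}
If $s\geq3$ and $j\geq2s-4$, then $E_2^{s,2^j}=0$.
\end{thm}

Lin goes on to show that $E_2^{s,2^j+u}=0$ for $u\geq0$, $s\geq u+3$ and $j$ large, and he concludes that the Kervaire differentials have unbounded length. We use his Cartan--Eilenberg recursion to compute $E_2^{s,2^j+u}$ for arbitrary fixed $s$ and $u$. We then determine the differentials between these groups.

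The guiding idea is the classical description of $\eta_j$ as a Toda bracket $\langle\theta_{j-1},2,\eta\rangle$, available whenever the Kervaire element $\theta_{j-1}$ exists and has order two. By Hill--Hopkins--Ravenel (\cite{HHR}), it does not exist for $j\geq8$. For large $j$, however, it exists modulo any prescribed Adams filtration, and that is enough to compute the filtration of a product. The same idea answers the question of whether $\eta_j$ can be chosen to have order two, as it can for $j\leq5$.

\begin{thm}\label{thm:order}
Let $\eta_j$ be any element detected by $h_1h_j$. For $j\geq8$, the element $2\eta_j$ is nonzero and is detected by $h_1^2h_{j-1}^2$. The Adams filtration of $4\eta_j$ tends to infinity with $j$.
\end{thm}

For $j=6$, this hidden extension appears in the calculations of Isaksen--Wang--Xu (\cite{IWX}). Our methods see only bounded filtrations, so they do not decide the following.

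\begin{ques}
Can $\eta_j$ be chosen with $4\eta_j=0$ for all $j$?
\end{ques}

Section~\ref{sec:recollections} collects the results that we quote. In Section~\ref{sec:comparison} we compare the sphere with a two-cell complex and deduce upper and lower bounds for the filtration of $\beta\eta_j$. Sections~\ref{sec:one} and~\ref{sec:two} together prove the Main Theorem, and Section~\ref{sec:order} proves Theorem~\ref{thm:order}. One estimate in the mod 2 Moore spectrum is postponed to the appendix.

\section{Recollections on Comodules, Synthetic Spectra, and the Image of $J$}\label{sec:recollections}

All spectra are completed at 2. We write $\AF(\alpha)$ for the Adams filtration of $\alpha$, with $\AF(0)=\infty$, and $\operatorname{ord}_2$ for the 2-adic valuation.

\subsection{Comodules}

For a comodule $M$ over the dual Steenrod algebra $\mathcal A_*=\F[\xi_1,\xi_2,\dots]$, put $\Ext^{s,t}(M)=\Ext_{\mathcal A_*}^{s,t}(\F,M)$. We omit $M$ when it is $\F$. Let $\mathcal P\subset\mathcal A_*$ be the Hopf subalgebra of squares and let $\mathcal E$ be the exterior quotient. Burklund--Xu (\cite{BX}) and Lin (\cite{WLin}) use the Cartan--Eilenberg spectral sequence of this extension to work in high stems, and so shall we.

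Write $\Sigma$ for the shift of internal degree. Write $\Psi$ for the functor from $\mathcal A_*$-comodules to $\mathcal P$-comodules that doubles degrees and squares the coefficients of the coaction. Let $V$ be the comodule with basis $x_0,x_1,\dots$, where
\[
|x_i|=2^i,\qquad \psi(x_i)=\sum_{k=0}^i\xi_{i-k}^{2^k}\otimes x_k,
\]
and let $R_m=\operatorname{Sym}^m(V)$. Since $V/\F x_0\cong\Psi V$, the powers of $x_0$ give a finite filtration of $R_m$ with quotients $\Sigma^c\Psi R_{m-c}$ for $0\leq c\leq m$.

\begin{prop}[{\cite[(3.2) and Lemma 3.3]{WLin}}]\label{prop:exterior}
There are isomorphisms of $\mathcal P$-comodules
\[
\Ext_{\mathcal E}^0(\F,R_m)\cong\Sigma^{m-2\lfloor m/2\rfloor}\Psi R_{\lfloor m/2\rfloor},
\qquad
\Ext_{\mathcal E}^q(\F,R_m)\cong\Sigma^{-q}\Psi Z_m^q\quad(q>0),
\]
where $Z_m^q$ fits into an exact sequence of $\mathcal A_*$-comodules
\[
0\to Z_m^q\to R_m\otimes R_q\to R_{m-1}\otimes R_{q+1}\to\dots\to R_0\otimes R_{q+m}\to0.
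\]
\end{prop}

\subsection{Synthetic Spectra}

We use Pstr\k{a}gowski's $H\F$-synthetic spectra (\cite{Pstragowski}), implicitly completed. The synthetic analogue of a spectrum $Y$ is $\nu Y$, and $\Sy=\nu S$. Homotopy groups $\pi_{n,s}$ are indexed by stem and filtration. The deformation parameter is $\lambda\in\pi_{0,-1}\Sy$, and the categorical suspension is $\Sigma^{1,-1}$. Inverting $\lambda$ is called \emph{realization}. For finite $Y$ we use the following facts from \cite[Section 9 and Appendix A]{BHS}; the last is in \cite[Appendix C]{BHSGalois}.

\begin{enumerate}
\item[(S1)] The group $\pi_{n,s}(\nu Y/\lambda)$ is $E_2^{s,n+s}(Y)$, and the $\lambda$-Bockstein spectral sequence is the Adams spectral sequence. In particular, a class lifts to $\nu Y/\lambda^r$ exactly when $d_2,\dots,d_r$ vanish on it. The kernel of the map induced by $\lambda^{r-1}\colon\Sigma^{0,1-r}\nu Y/\lambda\to\nu Y/\lambda^r$ consists of the boundaries of $d_2,\dots,d_r$.
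\item[(S2)] Realization maps $\pi_{n,s}\nu Y$ onto the subgroup of $\pi_nY$ of filtration at least $s$, compatibly with detection. It is an isomorphism for $s\leq0$.
\item[(S3)] There is a lift $\tilde2\in\pi_{0,1}\Sy$ of $h_0$ with $\lambda\tilde2=2$, and its cofiber is $\nu(S/2)$.
\item[(S4)] The quotients $\Sy/\lambda^r$ form a tower of commutative algebras.
\end{enumerate}

\subsection{The Image of $J$}

\begin{thm}[{\cite{AdamsJ}, \cite[Theorem 1.1]{DM}; see also \cite[Section 3.4]{Ravenel}}]\label{thm:imJ}
For $k\geq0$, the classes
\[
P^kh_1,\qquad h_1P^kh_1,\qquad h_1^2P^kh_1,\qquad P^kc_0,\qquad h_1P^kc_0
\]
are nonzero on the $E_\infty$ page. Their filtrations are $4k+1$, $4k+2$, $4k+3$, $4k+3$ and $4k+4$. For $k\geq1$, a generator $\rho_{8k+7}$ of the image of $J$ in stem $8k+7$ satisfies
\[
\AF(\rho_{8k+7})\geq4k+1-\operatorname{ord}_2(k+1),
\]
and $\eta^2\rho_{8k+7}$ is detected by $h_1P^kc_0$.
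\end{thm}

The last result that we quote goes back to Mahowald (\cite{MahowaldOrder}). It is part of the $v_1$-banded vanishing line for the Moore spectrum.

\begin{thm}[{\cite[Section 15]{BHS}, \cite{Chang}}]\label{thm:band}
For $n\geq29$, $K(1)$-localization is injective on the subgroup of $\pi_n(S/2)$ of Adams filtration at least $n/5+5$.
\end{thm}

\section{Obtaining the Filtration Bounds}\label{sec:comparison}

We first describe the $E_2$ page near stem $2^j$, then the differentials, and finally multiplication by $\eta_j$. The phrase ``for $j\gg0$'' allows the threshold to depend on everything that has been fixed beforehand.

\subsection{The $E_2$ Page}

\begin{prop}\label{prop:E2}
Fix integers $s$ and $u$. For $j\gg0$, the map
\[
\Ext^{s-1,u}\oplus\Ext^{s-2,u}\longrightarrow\Ext^{s,2^j+u},\qquad(x,y)\longmapsto xh_j+yh_{j-1}^2
\]
is an isomorphism.
\end{prop}

\begin{proof}
In the derived category of $\mathcal A_*$-comodules, let $K_j$ be the cone of
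\[
(h_j,h_{j-1}^2)\colon\Sigma^{2^j}\F[-1]\oplus\Sigma^{2^j}\F[-2]\longrightarrow\F.
\]
For a comodule $M$, put $D_j^{a,u}(M)=\Ext^{a,2^j+u}(K_j\otimes M)$. These groups sit in a long exact sequence
\[
\cdots\to\Ext^{a-1,u}(M)\oplus\Ext^{a-2,u}(M)\to\Ext^{a,2^j+u}(M)\to D_j^{a,u}(M)\to\cdots
\]
and vanish for $a<0$. Call $M$ \emph{$s$-good} if, for each $u$ and each $a\leq s$, we have $D_j^{a,u}(M)=0$ for $j\gg0$. We must show that $\F$ is $s$-good for every $s$. The $s$-good comodules are closed under shifts and extensions. A comodule with a finite right resolution by $s$-good comodules is also $s$-good.

Suppose that $\Ext_{\mathcal E}^q(\F,M)\cong\Sigma^{c_q}\Psi N_q$ for all $q\geq0$. For $j\geq2$, the complex $K_j$ is inflated from the complex $\Psi K_{j-1}$ of $\mathcal P$-comodules. The latter is built from three shifts of the unit, so tensoring with it commutes with derived $\mathcal E$-primitives. The Cartan--Eilenberg spectral sequence for $K_j\otimes M$ therefore takes the form
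\begin{equation}\label{eq:CE}
D_{j-1}^{a,(u-c_q)/2}(N_q)\Longrightarrow D_j^{a+q,u}(M),
\end{equation}
where a term is zero if $u-c_q$ is odd. In particular, $M$ is $s$-good if each $N_q$ is $(s-q)$-good.

Let $\mathcal M$ be the collection of tensor products $R_{m_1}\otimes\dots\otimes R_{m_l}$, and call $m_1+\dots+m_l$ the \emph{size} of such a product. We show by induction on $s$ that every member of $\mathcal M$ is $s$-good. This is automatic for $s<0$. Assume it for $s-1$, and argue by a second induction on the size.

\emph{Size zero.} Here $M=\F$, and Proposition~\ref{prop:exterior} gives $N_q=R_q$ and $c_q=-q$. For fixed $u$ and $j\gg0$, the terms of \eqref{eq:CE} with $q\geq1$ and $a+q\leq s$ vanish. Hence $D_j^{s,u}(\F)$ is zero if $u$ is odd, and is a quotient of $D_{j-1}^{s,u/2}(\F)$ if $u$ is even. Halving $u$ finitely many times disposes of every $u\neq0$.

For $u=0$, recall that $\Ext^{0,2^j}=0$, and that $\Ext^{1,2^j}$ and $\Ext^{2,2^j}$ have bases $h_j$ and $h_{j-1}^2$. So $D_j^{s,0}(\F)$ is zero for $s\leq2$ and equals $\Ext^{s,2^j}$ for $s\geq3$. The latter vanishes for $j\gg0$ by Theorem~\ref{thm:lin}.

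\emph{Positive size.} Write $M=R_m\otimes N$ with $m>0$ and $N\in\mathcal M$. After filtering each factor of $N$ by powers of $x_0$, it suffices to treat $R_m\otimes\Sigma^c\Psi N'$, where $N'\in\mathcal M$ has size at most that of $N$. Since $\mathcal E$ coacts trivially on $\Psi N'$, Proposition~\ref{prop:exterior} shows that \eqref{eq:CE} applies with
\[
N_0=R_{\lfloor m/2\rfloor}\otimes N',\qquad N_q=Z_m^q\otimes N'\quad(q>0).
\]
The comodule $N_0$ has smaller size than $M$, so it is $s$-good. For $q>0$, the comodule $N_q$ has a finite right resolution by members of $\mathcal M$, so it is $(s-1)$-good. This completes both inductions.
\end{proof}

\subsection{The Differentials}

Define a synthetic spectrum $X$ by the cofiber sequence
\[
\Sy\xrightarrow{\ 2\ }\Sy\xrightarrow{\ \iota\ }X\xrightarrow{\ p\ }\Sigma^{1,-1}\Sy.
\]
Its realization is $S/2$, but $X$ differs from $\nu(S/2)$. Since $2=\lambda\tilde2$, the groups $\pi_{*,*}(X/\lambda)$ form a free $\Ext$-module on $\iota$ and a class $\iota'\in\pi_{1,-1}(X/\lambda)$, and the first $\lambda$-Bockstein sends $\iota'$ to $h_0\iota$.

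\begin{prop}\label{prop:model}
Fix $r\geq2$. For $j\gg0$ there is a map of $\Sy/\lambda^r$-modules
\[
f_j\colon\Sigma^{2^j-2,2}X/\lambda^r\longr\Sy/\lambda^r
\]
whose reduction modulo $\lambda$ sends $\iota$ to $h_{j-1}^2$ and $\iota'$ to $h_j$. For each fixed $(n,s)$ and $j\gg0$, any such map induces an isomorphism
\[
\pi_{n,s}(X/\lambda^r)\cong\pi_{n+2^j-2,s+2}(\Sy/\lambda^r).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:E2}, the following hold in filtrations at most $r+2$ when $j\gg0$: stem $2^j-3$ is zero, and stem $2^j-2$ is spanned by the classes $h_0^kh_{j-1}^2$. The first statement shows that $h_{j-1}^2$ lifts to an element
\[
\theta\in\pi_{2^j-2,2}(\Sy/\lambda^r).
\]
The second shows that $\pi_{2^j-2,3}(\Sy/\lambda^{r-1})$ is generated by the elements $\lambda^k\tilde2^{k+1}\theta=2^k\tilde2\theta$. This group is therefore cyclic on $\tilde2\theta$.

Let $\partial$ be the boundary map of the cofiber sequence
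\[
\Sigma^{0,-1}\Sy/\lambda^{r-1}\xrightarrow{\ \lambda\ }\Sy/\lambda^r\longrightarrow\Sy/\lambda.
\]
Then $\partial h_j=c\cdot\tilde2\theta$ for some integer $c$, and Adams's differential $d_2(h_j)=h_0h_{j-1}^2\neq0$ shows that $c$ is odd. Exactness gives $2c\,\theta=\lambda\partial h_j=0$. Thus $2\theta=0$, and $\theta$ extends over $X$. Let $f_j$ be the corresponding map of $\Sy/\lambda^r$-modules.

Modulo $\lambda$, the class $f_j(\iota')\in\Ext^{1,2^j}$ has Bockstein $h_0h_{j-1}^2\neq0$, so it is $h_j$. The reduction of $f_j$ is therefore the map of Proposition~\ref{prop:E2}. Now apply the five lemma to the sequences
\[
\Sigma^{0,1-k}\Sy/\lambda\to\Sy/\lambda^k\to\Sy/\lambda^{k-1},\qquad2\leq k\leq r,
\]
and their tensor products with $X$. For fixed $(n,s)$, only finitely many bidegrees occur in this induction, so a single threshold for $j$ works for all of them.
\end{proof}

\subsection{Multiplication by $\eta_j$}

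Let $\tilde\eta\in\pi_{1,1}\Sy$ lift $h_1$. The groups $\pi_{1,1}\Sy$ and $\pi_{2,0}\Sy$ have order two, with generators $\tilde\eta$ and $\lambda^2\tilde\eta^2$. Hence realization identifies $\pi_{2,0}X$ with $\pi_2(S/2)\cong\mathbb Z/4$. Choose a generator $\hat\eta\in\pi_{2,0}X$, and write $\bar\eta\in\pi_2(S/2)$ for its realization. Then
\begin{equation}\label{eq:etahat}
p(\hat\eta)=\tilde\eta,\qquad2\hat\eta=\lambda^2\tilde\eta^2\iota.
\end{equation}

For each $j\geq3$, choose $\eta_j$ as in Theorem~\ref{thm:eta} and a lift $\tilde\eta_j\in\pi_{2^j,2}\Sy$.

\begin{cor}\label{cor:eta}
Fix $r\geq2$. For $j\gg0$, the map $f_j$ can be chosen so that $f_j(\hat\eta)$ is the image of $\tilde\eta_j$ in $\pi_{2^j,2}(\Sy/\lambda^r)$.
\end{cor}

\begin{proof}
Stem 2 of $\pi_{*,*}(X/\lambda)$ is spanned by $h_1\iota'$ and $h_1^2\iota$. By \eqref{eq:etahat}, the group $\pi_{2,0}(X/\lambda^r)$ is therefore generated by $\hat\eta$. Proposition~\ref{prop:model} now shows that the image of $\tilde\eta_j$ is a multiple of $f_j(\hat\eta)$. The multiple is odd because $h_1h_j\neq0$. Replace $f_j$ by $-f_j$ if necessary.
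\end{proof}

The next two propositions bound the filtration of $\beta\eta_j$ in terms of data that do not involve $j$.

\begin{prop}\label{prop:upper}
If $\beta\in\pi_nS$ and $\eta\beta\neq0$, then for $j\gg0$,
\[
\AF(\beta\eta_j)\leq\AF(\eta\beta)+1.
\]
In particular, $\beta\eta_j\neq0$.
\end{prop}

\begin{proof}
Put $m=\AF(\eta\beta)$ and $r=m+2$, and lift $\beta$ to $\tilde\beta\in\pi_{n,0}\Sy$. Take $j$ so large that Corollary~\ref{cor:eta} applies and $f_j$ is injective on $\pi_{n+2,-2}(X/\lambda^r)$.

Suppose that $\AF(\beta\eta_j)\geq r$. Realization is injective in filtration 0, so (S2) shows that $\lambda^2\tilde\beta\tilde\eta_j\in\pi_{n+2^j,0}\Sy$ is divisible by $\lambda^r$. Its image in $\Sy/\lambda^r$, which is $f_j(\lambda^2\tilde\beta\hat\eta)$, is then zero. It follows that $\lambda^2\tilde\beta\hat\eta=0$ in $X/\lambda^r$.

Applying $p$, we find that $\lambda^2\tilde\beta\tilde\eta\in\pi_{n+1,-1}\Sy$ is divisible by $\lambda^r$. Hence $\AF(\eta\beta)\geq r-1=m+1$, a contradiction.
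\end{proof}

\begin{prop}\label{prop:lower}
Let $\beta\in\pi_nS$ and $b\geq1$. If $\beta\bar\eta\in\pi_{n+2}(S/2)$ has Adams filtration at least $b$, then for $j\gg0$,
\[
\AF(\beta\eta_j)\geq b+1.
\]
\end{prop}

\begin{proof}
By (S3), the factorization $2=\lambda\tilde2$ induces a map
\[
\Sigma^{0,-1}\nu(S/2)\longrightarrow X
\]
which is $\lambda$ on the bottom cell and the identity on the top cell. Its realization is the identity of $S/2$. So $\beta\bar\eta$ is the realization of some $\zeta\in\pi_{n+2,b-1}X$.

Lift $\beta$ to $\tilde\beta\in\pi_{n,0}\Sy$. The elements $\tilde\beta\hat\eta$ and $\lambda^{b-1}\zeta$ agree after inverting $\lambda$, so
\[
\lambda^N\tilde\beta\hat\eta=\lambda^{N+b-1}\zeta
\]
for some $N\geq2$. Note that $N$ has been chosen without reference to $j$. With $r=N+b-1$, the left side vanishes in $X/\lambda^r$. By Corollary~\ref{cor:eta}, the element $\lambda^N\tilde\beta\tilde\eta_j\in\pi_{n+2^j,2-N}\Sy$ is divisible by $\lambda^r$ for $j\gg0$. Its realization therefore has filtration at least $2-N+r=b+1$.
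\end{proof}

\section{The $\beta\eta_j$ Families}\label{sec:one}

We begin with the lines that can be reached without a hidden extension.

\begin{thm}\label{thm:one}
The Main Theorem holds for $s=2,6,10$, and for every $s\geq3$ with $s\not\equiv2\pmod4$.
\end{thm}

The proof has two steps. We first reduce the problem to finding a single $\eta$-multiple in the right filtration, and then we exhibit such multiples.

\begin{prop}\label{prop:criterion}
If $\AF(\beta)\geq s-2$ and $\AF(\eta\beta)\leq s-1$, then $\AF(\beta\eta_j)=s$ for $j\gg0$.
\end{prop}

\begin{proof}
Since $\AF(\eta_j)=2$, the product has filtration at least $s$. Proposition~\ref{prop:upper} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
It suffices to find a permanent cycle $y$ of filtration $s-2$ such that $h_1y$ is nonzero on the $E_\infty$ page. Any $\beta$ detected by $y$ then satisfies the hypotheses of Proposition~\ref{prop:criterion}. We use the following classes, where $k\geq0$:
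\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
s&y&\text{class detecting }\beta\eta_j&\text{stem}\\ \hline
2&1&h_1h_j&2^j\\
4k+3&P^kh_1&h_1h_jP^kh_1&2^j+8k+1\\
4k+4&h_1P^kh_1&h_1^2h_jP^kh_1&2^j+8k+2\\
4k+5&P^kc_0&h_1h_jP^kc_0&2^j+8k+8\\
6&d_0&h_1h_jd_0&2^j+14\\
10&Pd_0&h_1h_jPd_0&2^j+22
\end{array}
\]
The three periodic rows are covered by Theorem~\ref{thm:imJ}. For the last two, the classes $d_0$, $h_1d_0$, $Pd_0$ and $h_1Pd_0$ are nonzero at $E_\infty$ in stems 14, 15, 22 and 23 (\cite{IWX}, \cite{Ravenel}).
\end{proof}

\section{The $\rho_{8k+7}\eta_i\eta_j$ Family}\label{sec:two}

The lines $s=4k+6$ with $k\geq2$ remain.

\begin{thm}\label{thm:two}
Let $k\geq2$. For $i\gg0$, and then for $j\gg0$ depending on $i$,
\[
\AF(\rho_{8k+7}\eta_i\eta_j)=4k+6.
\]
\end{thm}

To apply Proposition~\ref{prop:criterion}, we need an $\eta$-multiple of filtration $4k+5$. Theorem~\ref{thm:imJ} does not provide one, so we construct it using a first factor $\eta_i$. Write $\rho=\rho_{8k+7}$. Adding filtrations gives only
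\[
\AF(\rho\eta_i)\geq4k+3-\operatorname{ord}_2(k+1),
\]
so we must show that this product is a hidden extension.

\subsection{The Lower Bound}

\begin{prop}\label{prop:rholower}
For $k\geq2$ and $i\gg0$, we have $\AF(\rho\eta_i)\geq4k+4$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:moore} in the appendix, $\rho\bar\eta\in\pi_{8k+9}(S/2)$ has filtration at least $4k+3$. Apply Proposition~\ref{prop:lower}.
\end{proof}

\subsection{The Upper Bound}

\begin{prop}\label{prop:rhoupper}
For $k\geq1$ and $i\gg0$, we have $\AF(\eta\rho\eta_i)\leq4k+5$.
\end{prop}

\begin{proof}
Theorem~\ref{thm:imJ} gives $\AF(\eta^2\rho)=4k+4$. Apply Proposition~\ref{prop:upper} with $\beta=\eta\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix $i$ large enough for Propositions~\ref{prop:rholower} and~\ref{prop:rhoupper}. Then $\beta=\rho\eta_i$ satisfies the hypotheses of Proposition~\ref{prop:criterion} with $s=4k+6$.
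\end{proof}

Theorems~\ref{thm:one} and~\ref{thm:two} supply an element $\beta$ for every $s\geq2$. The products $\beta\eta_j$ lie in distinct stems, so the $s$-line of the $E_\infty$ page is infinite-dimensional. The lines $s=0,1$ are finite-dimensional by \cite{Adams}. This proves the Main Theorem.

\section{The $2\eta_j$ Family}\label{sec:order}

We now prove Theorem~\ref{thm:order}. Its first assertion involves only filtrations at most 4, where the $E_2$ page is known. This allows us to replace $j\gg0$ by an explicit range.

\begin{prop}
For $j\geq8$, the element $2\eta_j$ is nonzero and is detected by $h_1^2h_{j-1}^2$.
\end{prop}

\begin{proof}
The presentation of $\Ext^{\leq4,*}$ in \cite{WHLin} gives the following for $j\geq8$:
\begin{enumerate}
\item In filtrations 3 and 4, stem $2^j-2$ is spanned by $h_0h_{j-1}^2$ and $h_0^2h_{j-1}^2$.
\item Stem $2^j$ is zero in filtration 3, and $h_1^2h_{j-1}^2\neq0$.
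\item Stem $2^j+1$ is zero in filtrations at most 2.
\end{enumerate}
By \cite{BX}, the class $h_{j-1}^2$ survives to $E_5$, so it lifts to an element $\theta\in\pi_{2^j-2,2}(\Sy/\lambda^3)$. Using (1), the construction in Proposition~\ref{prop:model} produces $f_j$ with $r=3$.

Both $\tilde\eta_j$ and $f_j(\hat\eta)$ reduce to $h_1h_j$ modulo $\lambda$. By (2), their difference lies in the image of
\[
\lambda^2\colon\pi_{2^j,4}(\Sy/\lambda)\longrightarrow\pi_{2^j,2}(\Sy/\lambda^3),
\]
and so it is killed by 2. Equation \eqref{eq:etahat} now gives
\[
2\tilde\eta_j=f_j(2\hat\eta)=\lambda^2\tilde\eta^2\theta\quad\text{in }\pi_{2^j,2}(\Sy/\lambda^3).
\]
In particular, $2\tilde\eta_j=\lambda^2w$ for some $w\in\pi_{2^j,4}\Sy$.

By (3), no Adams differential enters stem $2^j$ in filtration 4. So the displayed map $\lambda^2$ is injective by (S1), and $w$ reduces to $h_1^2h_{j-1}^2$. For the same reason this class is nonzero at $E_\infty$. It therefore detects the realization of $w$, which is $2\eta_j$.
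\end{proof}

\begin{prop}
For each $r\geq2$, we have $\AF(4\eta_j)\geq r+2$ for $j\gg0$.
\end{prop}

\begin{proof}
Since $4\hat\eta=0$, Corollary~\ref{cor:eta} shows that $4\tilde\eta_j$ is divisible by $\lambda^r$.
\end{proof}

\section{Appendix}

Here we prove the estimate in the Moore spectrum that was used in Section~\ref{sec:two}. Write $L$ for $K(1)$-localization, and keep the names $\iota$ and $p$ for the maps in the cofiber sequence $S\to S/2\to\Sigma S$.

\begin{prop}\label{prop:moore}
For $k\geq2$, the element $\rho_{8k+7}\bar\eta\in\pi_{8k+9}(S/2)$ has Adams filtration at least $4k+3$.
\end{prop}

\begin{proof}
We first show that every element of $\pi_{8k+9}L(S/2)$ comes from an element of $\pi_{8k+9}(S/2)$ of filtration at least $4k+3$.

Let $\epsilon\in\pi_8S$ and $\mu\in\pi_9S$ be detected by $c_0$ and $Ph_1$. Then $\pi_8LS\cong\mathbb Z/2$ is generated by $\epsilon$, and $\pi_9LS\cong(\mathbb Z/2)^2$ is generated by $\eta\epsilon$ and $\mu$. The $E_2$ page vanishes in stem 8 above filtration 3, so $\pi_{8,4}\Sy=0$. A lift of $\epsilon$ to $\pi_{8,3}\Sy$ is therefore killed by $\tilde2$. By (S3), there is an element $\bar\epsilon\in\pi_9(S/2)$ of filtration at least 3 with $p(\bar\epsilon)=\epsilon$.

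The images of $\bar\epsilon$, $\iota\eta\epsilon$ and $\iota\mu$ generate $\pi_9L(S/2)$, and all three elements have filtration at least 3. The Adams self-map $\Sigma^8S/2\to S/2$ has filtration 4 and is a $K(1)$-equivalence. Applying it $k$ times proves our first claim.

We may thus choose $z\in\pi_{8k+9}(S/2)$ with $\AF(z)\geq4k+3$ such that
\[
x=\rho_{8k+7}\bar\eta-z
\]
is $K(1)$-locally zero. It remains to show that $x=0$. Since $\AF(\bar\eta)\geq1$, Theorem~\ref{thm:imJ} gives
\[
\AF(x)\geq4k+2-\operatorname{ord}_2(k+1).
\]

If $k\geq3$, then $\operatorname{ord}_2(k+1)\leq k-1$, and so
\[
\AF(x)\geq3k+3\geq\frac{8k+9}{5}+5.
\]
Theorem~\ref{thm:band} shows that $x=0$.

If $k=2$, then $x$ lies in stem 25 and has filtration at least 10. In stem 24, the $E_\infty$ page of the sphere is spanned by $h_1h_4c_0$ in filtration 5 and $P^2c_0$ in filtration 11 (\cite{IWX}). The element detected by $P^2c_0$ is $\eta\rho_{23}$, which is $K(1)$-locally nonzero. Hence $p(x)=0$, and $x=\iota y$ for some $y\in\pi_{25}S$. The group $\pi_{25}S\cong(\mathbb Z/2)^2$ maps isomorphically to $\pi_{25}LS$, and the latter injects into $\pi_{25}L(S/2)$ because it has exponent two. So $y=0$, and again $x=0$.
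\end{proof}

\end{document}
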